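\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Vanishing viscosity without convexity]{Loss of Compactness and Regularity in the Vanishing Viscosity Limit for Nonconvex Hamilton--Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

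\begin{abstract}
For a uniformly convex Hamiltonian and smooth data, the vanishing viscosity approximations $u^\ep$ of $u_t+H(Du)=0$ converge at the averaged rate $O(\ep)$, their gradients converge in $L^1$, and $Du$ has bounded variation. We show that all three statements fail without convexity, even though $H=H(p)$ and the initial datum are $C^\infty$. In dimension $n\ge5$ we give an example with an open set on which $u$ is smooth, $u^\ep-u\ge c\sqrt\ep$, and no subsequence of $Du^\ep$ converges in measure. In dimension $n\ge4$ we show that $Du$ can violate any prescribed $L^1$ modulus of continuity. The proofs use explicit sub- and supersolutions, which make a smooth Hamiltonian generate the distance function to a fractal set.
\end{abstract}

\maketitle

\section{Introduction}

We consider on the flat torus $\T^n$ the Cauchy problem
\begin{equation}\label{eq:HJ}
u_t+H(Du)=0\quad\text{in }\T^n\times(0,\infty),\qquad u(\cdot,0)=g,
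\end{equation}
together with its viscous regularization
\begin{equation}\label{eq:HJep}
u^\ep_t+H(Du^\ep)=\ep\Delta u^\ep\quad\text{in }\T^n\times(0,\infty),\qquad u^\ep(\cdot,0)=g .
\end{equation}
Our examples will satisfy
\begin{equation}\label{eq:ass}
g\in C^\infty(\T^n),\qquad H\in C^\infty(\R^n),\qquad H(p)=|p|^2\ \text{ outside a ball}.
\end{equation}
The gradients $Du^\ep$ are then uniformly bounded. If $u$ is the viscosity solution of \eqref{eq:HJ}, the estimate of Crandall and Lions \cite{CL} reads
\begin{equation}\label{eq:CL}
\|u^\ep(\cdot,t)-u(\cdot,t)\|_{L^\infty}\le C\sqrt{\ep t}.
\end{equation}
In particular $Du^\ep\rightharpoonup Du$ weakly. For convex $H$ much more is true. We ask whether smoothness of $H$ and $g$ alone gives any of the following:
\begin{enumerate}
\item[(Q1)] strong convergence of $Du^\ep$, at least where $u$ is smooth;
\item[(Q2)] a rate better than $\sqrt\ep$, on average or almost everywhere;
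\item[(Q3)] a bound for $Du$ in $BV$, or in some fractional Sobolev space.
\end{enumerate}

\subsection{Background and motivation}

The gradient $v=Du^\ep$ solves $v_t+D(H(v))=\ep\Delta v$. For $n=1$ this is a scalar conservation law, and Kruzhkov's theory \cite{Kr} answers (Q1) and (Q3) positively for every $H$. For uniformly convex $H$ in any dimension, the semiconcavity estimate $D^2u^\ep\le C$ does the same \cite{Lions}. It also gives the rate $O(\ep)$ in $L^1$; see Lin and Tadmor \cite{LT}.

The convex theory has recently been refined. Chaintron and Daudin \cite{CD} and Cirant and Goffi \cite{CG} improved \eqref{eq:CL} to $O(\ep|\log\ep|)$ for uniformly convex Hamiltonians. Liu, Tran and Yu \cite{LTY} obtained the rate $O(\ep)$ almost everywhere for quadratic Hamiltonians and semiconcave data. Qi \cite{Qi}, whose paper is our starting point, allowed a degenerate diffusion $a(x)\Delta u$ in the limit equation. That paper proves the logarithmic rate, and the rate $O(\ep)$ for the error tested against a smooth density.

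Several of these results use the nonlinear adjoint method. Evans \cite{Ev10} devised it to study the gradients $Du^\ep$ and their shocks for \emph{nonconvex} $H$; see also \cite{Ev14}. In that generality the method controls $\ep|D^2u^\ep|^2$ against the adjoint density, which does not give compactness of $Du^\ep$ with respect to Lebesgue measure. The exponent in \eqref{eq:CL} is known to be optimal in the maximum norm, by examples in which the datum has a corner \cite{QSTY}. To our knowledge, (Q1) and (Q3) have remained open for nonconvex $H$ when $n\ge2$.

Two other kinds of counterexample should be distinguished from ours. For hyperbolic systems in several space dimensions, Bressan \cite{Br} proved ill-posedness and De Lellis \cite{DL} proved blow-up of the $BV$ norm. Their systems do not come from a scalar equation with a comparison principle. For the stationary ergodic problem, whose limit equation has many solutions, the viscous solutions themselves may fail to converge \cite{LTY2}.

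\subsection{Main results}

The first theorem answers (Q1) and (Q2) negatively.

\begin{thm}\label{thm:1}
Let $n\ge5$. There are $H$ and $g$ satisfying \eqref{eq:ass}, a nonempty open set $O\subset\T^n\times(0,\infty)$ and a constant $c>0$ such that:
\begin{enumerate}
\item[(i)] $u\in C^\infty(O)$;
\item[(ii)] $u^\ep-u\ge c\sqrt\ep$ everywhere in $O$, for all small $\ep>0$;
\item[(iii)] whenever $B\subset\T^n$ is open and $B\times\{t\}\subset O$,
\[
\liminf_{\ep\to0}\int_B|Du^\ep(x,t)-Du(x,t)|\,dx\ge c\,|B| .
\]
\end{enumerate}
\end{thm}

Thus there is no sequence $\ep_j\to0$ along which $Du^{\ep_j}$ converges almost everywhere, or in any $L^p$. Moreover, \eqref{eq:CL} is sharp even for smooth data and after testing against a smooth density. In particular, the convexity hypothesis cannot be dropped from either main theorem of \cite{Qi}, already for $a\equiv0$.

The second theorem answers (Q3) negatively.

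\begin{thm}\label{thm:2}
Let $n\ge4$, and let $\varpi:(0,1)\to(0,\infty)$ be nondecreasing with $\varpi(0+)=0$. There are $H$ and $g$ satisfying \eqref{eq:ass} such that, for all $t$ in a nonempty open interval,
\[
\limsup_{r\to0+}\frac1{\varpi(r)}\int_{\T^n}|Du(x+re_1,t)-Du(x,t)|\,dx=\infty .
\]
\end{thm}

Taking $\varpi(r)=1/|\log r|$, we obtain a solution for which $Du(\cdot,t)$ belongs neither to $BV$ nor to $W^{s,1}$ for any $s>0$.

\subsection{Idea of the proof}

We first allow the Hamiltonian to depend on time, and consider a corner $\min\{0,y+w(x)\}$. One flow opens the corner into a fan of slopes. A second flow refocuses the fan, while translating different slopes by different vectors $d_i$. The corner then reappears with $w$ replaced by $\min_iw(\cdot-d_i)$. The Hamiltonians needed have size proportional to $\max|d_i|$, so infinitely many such steps fit into one $C^\infty$ Hamiltonian. They turn $w=|x|$ into the distance to a fractal set $K$. This is the source of Theorem~\ref{thm:2}.

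For Theorem~\ref{thm:1} we then pause for a long time $T$, during which viscosity smooths $w$ at the scale $\sqrt{\ep T}$. The set $K$ has a straight edge, near which it is nonuniform at every scale. A second sequence of steps spreads the values found near this edge over an open set. Without viscosity these values are constant. With viscosity they oscillate, with amplitude and wavelength of order $\sqrt{\ep T}$. All other errors are $O(\sqrt\ep)$ uniformly in $T$.

Finally, we remove the time dependence by adding two variables. The time-dependent equation governs the position of a sonic shock of an autonomous equation, and a smooth wave running into the shock serves as a clock.

Our barriers are envelopes in the spirit of Hopf's formula \cite{Hopf}. The copying step was suggested by viewing the slope as a martingale, as in the games with incomplete information of Cardaliaguet and Rainer \cite{CR}. Summing infinitely many small discrete choices goes back to Kupka's counterexample to Sard's theorem \cite{Ku}. That sonic shocks emit characteristics is classical in one dimension \cite{Da}.

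Section~\ref{sec:model} treats the time-dependent model and Section~\ref{sec:auto} makes it autonomous. Both theorems are proved in Section~\ref{sec:proofs}.

\section{A time-dependent model}\label{sec:model}

Until Proposition~\ref{prop:torus} we work on Euclidean space with Lipschitz data. Sub- and supersolutions are meant in the viscosity sense, and we use comparison and stability freely \cite{CIL}. Since no Hamiltonian depends on the space variables, solutions keep the Lipschitz constant of their data. We need the following standard form of \eqref{eq:CL}; compare \cite{Ev10,JK}.

\begin{lem}\label{lem:CL}
Let $v^a$ solve $v_t+H(t,Dv)=\sum_ia_iv_{x_ix_i}$, where $H$ is smooth, the $a_i\ge0$ are constants, and the datum is a fixed $L$-Lipschitz function. Then
\[
|v^a-v^{a'}|\le L\sqrt{2t}\,\sum_i\big|\sqrt{a_i}-\sqrt{a_i'}\big| .
\]
\end{lem}

\begin{proof}
By stability we may assume that the datum is smooth and all $a_i>0$. Let $\mathcal L$ be the linearized operator. For $k>0$,
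\[
\mathcal L\big(\pm\partial_{a_i}v+\tfrac k2v_{x_i}^2\big)\le|v_{x_ix_i}|-ka_iv_{x_ix_i}^2\le\frac1{4ka_i}.
\]
Hence $|\partial_{a_i}v|\le kL^2/2+t/(4ka_i)$. Optimize in $k$ and integrate in $a_i$.
\end{proof}

Let $m\in\{1,2\}$. We write $X=(x,y)\in\R^m\times\R$, and $P=(p,q)$ for the dual variable. A \emph{profile} is a function $\omega(X)=y+w(x)$ with $w$ $1$-Lipschitz. For a compact set $K\subset\R^{m+1}$ put
\[
\cM_K\omega(X):=\min_{\xi\in K}\omega(X-\xi).
\]
The class of profiles is preserved by $\cM_K$, by mollification and by the heat flow. The next lemma is the copying step.

\begin{lem}\label{lem:copy}
Let $D=\{d_1,\dots,d_N\}\subset\R^{m+1}$ with $|d_i|\le\rho$, and let $I\subset(0,1]$ be a closed interval of length $\delta>0$. There are smooth functions $\Gamma^\pm(P)$, affine in $p$ and vanishing at $P=0$, and numbers $q_1,\dots,q_N\in I$ such that:
\begin{enumerate}
\item[(i)] $\|\Gamma^\pm\|_{C^j(B_3)}\le C(j,N)\,\rho\,\delta^{-j-2}$ for all $j\ge0$;
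\item[(ii)] $\Gamma^-(P)+\Gamma^+(P)=d_i\cdot P$ whenever $q=q_i$;
\item[(iii)] for every profile $\omega$, evolving $\min\{0,\omega\}$ by $W_t+\Gamma^-(DW)=0$ for unit time, and then by $W_t+\Gamma^+(DW)=0$ for unit time, gives a function bounded below by $\min\{0,\cM_D\omega\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $1\le i<N$ let $J_i$ be the open middle third of $(\frac iN,\frac{i+1}N)$. Fix a smooth partition of unity $\chi_1,\dots,\chi_N$ on $\R$ such that $\chi_i=1$ on the component of $\R\setminus\bigcup J_l$ containing $i/N$. Fix $\beta\in C_c^\infty((0,1))$ with $\beta\ge0$, $\beta(i/N)=0$ for all $i$, and $\beta''\le-1$ on $\bigcup J_l$. With $\sigma=(q-\min I)/\delta$, set
\[
B(q)=\sum_i\chi_i(\sigma)d_i,\qquad c=2\|B''\|_\infty,\qquad V(q)=\tfrac c2q^2+c\delta^2\beta(\sigma),
\]
\[
\Gamma^-(P)=-V(q),\qquad \Gamma^+(P)=\tfrac c2q^2+B(q)\cdot P .
\]
Then (i) holds, and so does (ii) with $q_i$ corresponding to $\sigma=i/N$. Let $Q$ be the set of $q\in[0,1]$ with $\sigma\notin\bigcup J_l$. On $Q$ we have $B\in D$ and $B'=0$.

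By stability, it suffices to prove (iii) for smooth $\omega$. Consider
\[
W^-=\min_{q\in[0,1]}\{q\omega(X)+tV(q)\},\qquad
W^+=\min_{q\in Q}\big\{q\omega(X-tB(q))+V(q)-\tfrac c2tq^2\big\}.
\]
For each fixed $q$, the expressions in braces solve the equations with $\Gamma^-$ and $\Gamma^+$ respectively. Their spatial gradients $P$ have last component $q$, and $|P|\le\sqrt2$. Every supergradient of $W^\pm$ is an average of the space-time gradients of these solutions, with respect to a probability measure $\nu$ on the minimizers. Write $\bar P=(\bar p,\bar q)=\int P\,d\nu$. Then $W^\pm$ is a subsolution provided that
\begin{equation}\label{eq:jensen}
\Gamma^\pm(\bar P)\le\int\Gamma^\pm(P)\,d\nu .
\end{equation}
For $W^-$ and $t>0$, this holds because $\bar q$ is a competitor in the minimum. For $W^+$,
\[
\int\Gamma^+(P)\,d\nu-\Gamma^+(\bar P)=\int\Big[\tfrac c2(q-\bar q)^2+\big(B(q)-B(\bar q)\big)\cdot P\Big]d\nu .
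\]
Since $B'=0$ on $Q$, we have $|B(q)-B(\bar q)|\le\frac c4(q-\bar q)^2$ for $q\in Q$. This gives \eqref{eq:jensen}.

Now $W^-(\cdot,0)=\min\{0,\omega\}$. Next, $W^-(\cdot,1)=W^+(\cdot,0)$, because $V$ is concave on each component of $[0,1]\setminus Q$. Finally, $W^+(\cdot,1)\ge\min\{0,\cM_D\omega\}$, because $\beta\ge0$. Comparison gives (iii).
\end{proof}

Call $K\subset\R^{m+1}$ \emph{admissible} if it is a Minkowski sum $K=\sum_{k\ge1}D_k$, where the $D_k$ are nonempty finite sets of bounded cardinality and $D_k\subset B(0,C2^{-k})$. Given $q_0\in\{1,\frac34\}$, let $\Gamma_k^\pm$ be given by Lemma~\ref{lem:copy} for $D_k$ and
\[
I_k=q_0-\tfrac14+\Big[\tfrac1{4(k+1)},\tfrac1{4k}\Big].
\]
Let $a_k^-$ and $a_k^+$ be rescaled copies of a fixed nonnegative bump function, with integral $1$, supported in the first and second half of $(1-\frac1k,1-\frac1{k+1})$ respectively. Define the \emph{cascade}
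\[
\Gamma_{K,q_0}(t,P)=\sum_{k\ge1}\big[a_k^-(t)\Gamma_k^-(P)+a_k^+(t)\Gamma_k^+(P)\big].
\]
Each $C^j$ norm of the $k$th term on $\R\times B_3$ is at most $2^{-k}$ times a polynomial in $k$. Hence the cascade is smooth there, and it vanishes for $t\notin(0,1)$. By Lemma~\ref{lem:copy}(iii), induction and continuity in time, its inviscid flow satisfies
\begin{equation}\label{eq:cascade}
W(\cdot,0)\ge\min\{0,\omega\}\quad\Longrightarrow\quad W(\cdot,1)\ge\min\{0,\cM_K\omega\}.
\end{equation}

We now fix two admissible sets $K,K'$ and assemble the model. Put $\Gamma_0(P)=q^2-|p|^2-2q(1-q)$, and for $|P|\le2$ let
\begin{equation}\label{eq:program}
\Gamma(\vt,P)=
\begin{cases}
a_0(\vt)\Gamma_0(P),&\vt\le3,\\
\Gamma_{K,1}(\vt-3,P),&3\le\vt\le4,\\
-a_1(\vt)\,q(q-\frac34)^2,&4\le\vt\le6,\\
\Gamma_{K',3/4}(\vt-6,P),&6\le\vt\le7,\\
-a_2(\vt)\,q^2/2,&\vt\ge7.
\end{cases}
\end{equation}
The $a_i$ are smooth and nonnegative. We take $a_0=1$ on $(-\infty,2]$ and $a_0=0$ near $3$; $a_1\in C_c^\infty((4,6))$ with $a_1=1$ near $5$; and $a_2\in C_c^\infty((7,8))$ with integral $1$. For $|P|>2$ we multiply by a smooth cutoff in $P$ supported in $B_3$.

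Given $T\ge1$, fix a smooth \emph{clock} $\theta:\R\to[1,11]$ such that:
\begin{itemize}
\item $0\le\theta'\le1$, $\theta(\tau)=1$ for $\tau\le1$, and $\theta(\tau)=11$ for $\tau\ge T+20$;
\item $\theta'=1$ whenever $\theta\in[3,4]\cup[6,10]$;
\item $\theta=5$ on an interval $[\tau_p,\tau_p+T]$, which we call the \emph{pause}.
\end{itemize}
\emph{From now on $0<\ep\le T^{-6}$, so that $T\ep^{2/3}\le\sqrt\ep$. Constants $C$ may depend on $K$ and $K'$, but not on $T$ or $\ep$.}

Let $\varphi$ be smooth and concave, with $\varphi(s)=\min\{s,0\}$ for $|s|\ge1$. Let $w_{\rm in}$ be smooth and convex, with $w_{\rm in}(x)=|x|$ for $|x|\ge1$. Let $W^\ep$ solve
\begin{equation}\label{eq:W}
W^\ep_\tau+\Gamma(\theta(\tau),DW^\ep)=\ep\Delta W^\ep,\qquad W^\ep(\cdot,0)=W_{\rm in}:=\varphi(y+w_{\rm in}(x)),
\end{equation}
and let $W$ be the inviscid solution. Finally, set
\begin{equation}\label{eq:omega}
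\omega_0=y+|x|,\qquad\omega_1=\cM_K\omega_0,\qquad\omega^\ep=\cM_{K'}\,e^{\ep T\Delta}\omega_1,\qquad\omega^0=\cM_{K'}\omega_1 .
\end{equation}

During the pause, corners must be smoothed at a cost independent of $T$. For $a\in\{\frac15,\frac34\}$ define $R_a$ on $[0,1]$ by $R_a(0)=R_a'(0)=0$ and
\[
R_a''(\lambda)=\sqrt\ep+\frac{3\ep}{\lambda(\lambda-a)^2+\ep^{2/3}} .
\]
The last term has integral $O(\ep^{2/3})$. Therefore
\begin{equation}\label{eq:R}
0\le R_a\le C\sqrt\ep,\qquad\frac{3\ep}{R_a''(\lambda)}\le\min\big\{3\sqrt\ep,\ \lambda(\lambda-a)^2+\ep^{2/3}\big\}.
\end{equation}

\begin{prop}\label{prop:W}
The following hold.
\begin{enumerate}
\item[(a)] $|DW^\ep|^2\le2$ and $|W^\ep_\tau|+\ep|\Delta W^\ep|\le C$ for all $\tau\ge0$.
\item[(b)] $W(\cdot,1)=\min\{0,\omega_0\}$.
\item[(c)] If $8\le\theta(\tau)\le10$, then $W^\ep(\cdot,\tau)\ge\min_{q\in[0,1]}\{q\omega^\ep+q^2/2\}-C\sqrt\ep$.
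\end{enumerate}
\end{prop}

\begin{proof}
(a) The gradient bound is inherited from $W_{\rm in}$. The function $W^\ep_\tau$ is bounded at $\tau=0$ and solves the linearized equation with source $-\Gamma_\vt\theta'$. Since $\int\theta'=10$, it stays bounded. The equation then bounds $\ep\Delta W^\ep$.

(b) Comparing $\varphi$ and $w_{\rm in}$ with their tangents at points of norm one gives
\[
s\varphi'-\varphi\le\min\{\varphi',1-\varphi'\}\le2\varphi'(1-\varphi'),\qquad
w_{\rm in}-x\cdot Dw_{\rm in}\le1-|Dw_{\rm in}|\le1-|Dw_{\rm in}|^2 .
\]
For $0\le\tau<1$ the Hamiltonian is $\Gamma_0$. By the first inequality,
$(1-\tau)\varphi\big(\frac{y+\xi\cdot x}{1-\tau}\big)$ is a subsolution for every unit vector $\xi$. By the second, $y+(1-\tau)w_{\rm in}\big(\frac x{1-\tau}\big)$ is a supersolution, and so is $0$. These functions are correctly ordered with $W_{\rm in}$ at $\tau=0$. Let $\tau\to1$ and take the supremum over $\xi$.

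(c) By (b), $W(\cdot,1)=\sup_{|\xi|=1}\min\{0,y+\xi\cdot x\}$. This is a stationary subsolution while $\theta\le3$, since $\Gamma_0(q\xi,q)\le0$ for $q\in[0,1]$. While $4\le\theta\le6$, the function $\min\{0,\omega\}$ is a stationary subsolution for every profile $\omega$. Thus \eqref{eq:cascade} and Lemma~\ref{lem:CL} give
\[
W^\ep(\cdot,\tau_p)\ge\min\{0,\omega_1\}-C\sqrt\ep .
\]

Let $\Phi(s)=\min_{q\in[0,1]}\{qs+R_{3/4}(q)\}$. Then $\Phi\in C^{1,1}$, the minimizer is $q=\Phi'(s)$, and $|\Phi''|\le1/R_{3/4}''(q)$ almost everywhere. During the pause put
\[
\underline W=\Phi\big(e^{\ep(\tau-\tau_p)\Delta}\omega_1\big)-\ep^{2/3}(\tau-\tau_p).
\]
By \eqref{eq:R}, almost everywhere,
\[
\underline W_\tau+\Gamma(5,D\underline W)-\ep\Delta\underline W\le-\ep^{2/3}-q(q-\tfrac34)^2+\frac{2\ep}{R_{3/4}''(q)}\le0 .
\]
A locally $C^{1,1}$ function satisfying such an inequality almost everywhere is a viscosity subsolution \cite{Lions83}. Hence
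\[
W^\ep(\cdot,\tau_p+T)\ge\min\{0,e^{\ep T\Delta}\omega_1\}-C\sqrt\ep .
\]

The remaining time is at most $20$, so by Lemma~\ref{lem:CL} we may follow the inviscid flow from here. By \eqref{eq:cascade}, we have the lower bound $\min\{0,\omega^\ep\}-C\sqrt\ep$ when $\theta=7$. The subsolution $W^-$ from Lemma~\ref{lem:copy}, with $V(q)=q^2/2$, then gives (c).
\end{proof}

\section{Passage to an autonomous Hamiltonian}\label{sec:auto}

We add two real variables $\eta$ and $z$, and write $Y=(X,\eta)$ and $\tau=t+z$.

Let $\Gamma_*$ be defined by \eqref{eq:program} with $\Gamma_0$ replaced by $-2q(1-q)$. It is affine in $p$, and
\begin{equation}\label{eq:affine}
\Gamma(\vt,P)\ge\Gamma_*(\vt,P)=b(\vt,q)\cdot p+v(\vt,q)\qquad\text{for }|p|\le q\le1,\ \vt\in\R .
\end{equation}
Fix $A\ge1$ such that $|\Gamma_{\vt\vt}|\le A/2$, and $|\partial_\vt^j(b,v)|\le A/4$ for $j=1,2$ and $q\in[0,1]$. For $\lambda>0$ define
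\begin{equation}\label{eq:H1}
H_1(\lambda P,\lambda)=\min_{\vt\in\R}f(\vt),\qquad f(\vt)=\lambda\Gamma(\vt,P)+A\big(\tfrac12\lambda\vt^2-\vt\big).
\end{equation}
Since $\lambda A/2\le f''\le2\lambda A$, the minimizer is unique and nondegenerate, so $H_1$ is smooth. Observe that
\begin{equation}\label{eq:H1val}
H_1(\lambda P,\lambda)=\lambda\Gamma(1/\lambda,P)-\frac A{2\lambda}\qquad\text{if }\Gamma_\vt(1/\lambda,P)=0 .
\end{equation}

Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,\frac1{30}]$ and $\zeta=1$ on $[\frac1{20},\infty)$. By Proposition~\ref{prop:W}(a), we may fix $M$, independent of $T$ and $\ep$, with $M\ge1+\ep|\Delta W^\ep|$. Set
\[
\cH(\mathbf p,\lambda,\pi)=\zeta(\lambda)H_1(\mathbf p,\lambda)-(1-\zeta(\lambda))(\pi+M\lambda).
\]
Then $\cH\in C^\infty(\R^{m+3})$. We study the equation
\begin{equation}\label{eq:U}
U^\ep_t+\cH(D_XU^\ep,U^\ep_\eta,U^\ep_z)=\ep\Delta_YU^\ep,\qquad U^\ep(\cdot,0)=G .
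\end{equation}
The viscosity in $z$ will be restored at the end of the section. Every smooth function of $t+z$ solves the differential equation in \eqref{eq:U}.

We next describe the expected solution. Let $\psi(\tau)$ and $\gamma(\tau)$ satisfy
\[
\psi'=A\theta,\qquad\gamma'=A\theta^2/2 .
\]
For $0\le\lambda\le\frac18$ and $1\le\theta\le11$ put
\[
F(\lambda,\theta)=\tfrac16A\lambda\,(\theta-1/\lambda)_+^3,
\]
and continue $F(\cdot,\theta)$ to $[\frac18,1]$ by its tangent line at $\frac18$. Then $F$ is nonnegative, of class $C^{1,1}$, convex in $\lambda$, and zero for $\theta\le8$. Define
\begin{equation}\label{eq:cU}
\cU(\omega,\eta,\tau)=\psi(\tau)+\min_{\lambda,q\in[0,1]}\Big\{\lambda\big(\eta-\gamma(\tau)+q\omega+\tfrac12q^2\big)+F(\lambda,\theta(\tau))\Big\}.
\end{equation}
Let $\cR\subset\R^3$ be the nonempty bounded open set of $(\omega,\eta,\tau)$ such that
\[
9<\theta(\tau)<10,\qquad-\tfrac25<\omega<-\tfrac15,\qquad0<\gamma(\tau)-\eta+\tfrac12\omega^2<F_\lambda(\tfrac18,\theta(\tau)).
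\]
On $\cR$ the minimum in \eqref{eq:cU} is attained at $q=-\omega$ and at a point $\lambda\in(1/\theta,\frac18)$, where $F_{\lambda\lambda}>0$. Hence
\begin{equation}\label{eq:slope}
\cU\in C^\infty(\cR),\qquad\partial_\omega\cU=\lambda q\ge c_0:=\tfrac1{50}\quad\text{in }\cR .
\end{equation}

It remains to choose the datum $G$. By the method of characteristics, $W$ is smooth with bounded derivatives for small $\tau\ge0$, and extends to such a solution on $|\tau|\le2z_0$ for some $z_0\in(0,\frac14)$. Let $\chi\in C_c^\infty((-2z_0,2z_0);[0,1])$ equal $1$ on $[-z_0,z_0]$. Let $\nu:\R\to[0,1]$ be smooth, with $\nu=1$ on $(-\infty,\frac12]$ and $\nu=0$ on $[1,\infty)$. For a large constant $C'$ set
\begin{gather*}
\widetilde W(X,z)=\chi(z)W(X,z)+(1-\chi(z))\big(W_{\rm in}(X)+C'z\big),\\
G=\psi(z)+\nu(z)+\varphi\big(\eta-\gamma(z)+\widetilde W(X,z)-\nu(z)\big).
\end{gather*}
This function is smooth and Lipschitz. Since $\varphi(s)\le\min\{s,0\}$,
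\begin{equation}\label{eq:Gup}
G\le\psi+\nu\ \text{ everywhere},\qquad G\le\psi+\eta-\gamma+W\ \text{ for }0\le z\le z_0 .
\end{equation}
Moreover, for $z\ge0$,
\begin{equation}\label{eq:Glow}
G\ge\psi(z)+\min_{\lambda\in[0,1]}\big\{\lambda(\eta-\gamma(z)+W^\ep(X,z))+F(\lambda,\theta(z))\big\}-C\sqrt\ep .
\end{equation}
Indeed, for $z\le\frac12$ we have $F=0$, $\nu=1$ and $\widetilde W\ge W^\ep-C\sqrt\ep$, and we use $\varphi(s)\ge\min\{s,-1\}$. For $z\ge\frac12$, Proposition~\ref{prop:W}(a) gives $\widetilde W\ge W^\ep+1+\max F$ if $C'$ is large, and we use $\varphi(s)\ge\min\{s-1,0\}$.

\begin{lem}\label{lem:lower}
If $z>0$ and $8\le\theta(t+z)\le10$, then $U^\ep\ge\cU(\omega^\ep(X),\eta,t+z)-C\sqrt\ep$.
\end{lem}

\begin{proof}
Let
\[
\Psi(S,\tau)=\min_{\lambda\in[0,1]}\{\lambda S+F(\lambda,\theta(\tau))+R_{1/5}(\lambda)\}.
\]
Then $\Psi$ is locally $C^{1,1}$, the minimizer is $\lambda=\Psi_S$, and $\Psi_\tau=\theta'F_\theta(\lambda,\theta)$. Also $|\Psi_{SS}|\le1/R_{1/5}''(\lambda)$ almost everywhere. Choose a smooth nondecreasing function $\mathcal E$ with $\mathcal E(0)=0$, $\mathcal E'=3\sqrt\ep$ outside the pause, and $\mathcal E(T+20)\le C\sqrt\ep$. For $z>0$ put
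\[
\underline U=\psi(\tau)+\Psi\big(\eta-\gamma(\tau)+W^\ep(X,\tau),\tau\big)-\mathcal E(\tau)-\ep^{2/3}t .
\]
Let $\cG=f(\theta)-\min f\ge0$, where $f$ is as in \eqref{eq:H1} with $P=DW^\ep$ and $\lambda=\Psi_S$. Using \eqref{eq:W}, we compute almost everywhere
\begin{align*}
&\underline U_t+\cH(D\underline U)-\ep\Delta_Y\underline U\\
&\quad=-\zeta\,(\cG-\Psi_\tau+\mathcal E')-(1-\zeta)\lambda(M+\ep\Delta W^\ep)-\ep^{2/3}-\ep\Psi_{SS}(1+|DW^\ep|^2)\\
&\quad\le-\zeta\,(\cG-\Psi_\tau+\mathcal E')-(1-\zeta)\lambda-\ep^{2/3}+\frac{3\ep}{R_{1/5}''(\lambda)},
\end{align*}
where $\zeta=\zeta(\lambda)$. By \eqref{eq:R} and $\lambda(\lambda-\frac15)^2\le\lambda$, this is nonpositive once we check two facts.

First, $\cG\ge\Psi_\tau$. For $\theta\le8$ this is clear, since $F_\theta=0$. For $\theta>8$ and $\lambda\le\frac18$, formula \eqref{eq:H1val} gives $\cG=\frac12A\lambda(\theta-1/\lambda)^2\ge F_\theta\ge0$, with $\cG=F_\theta$ when $\lambda\ge1/\theta$. For fixed $P$ and $\theta$, the function $\cG$ is a supremum of affine functions of $\lambda$. It therefore stays above the tangent continuation $F_\theta$ for $\lambda\ge\frac18$.

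Second, $\cG\ge\lambda(\lambda-\frac15)^2$ during the pause. There $f'(5)=A(5\lambda-1)$ and $f''\le2A$, so $\cG\ge A(5\lambda-1)^2/4$.

Thus $\underline U$ is a subsolution in $\{z>0\}$. Since $\cH$ is nonincreasing in $\pi$, so is $\underline U-\delta/z$ for every $\delta>0$, and this function tends to $-\infty$ as $z\to0$. By \eqref{eq:Glow} and comparison, $U^\ep\ge\underline U-C\sqrt\ep$ in $\{z>0\}$. We conclude with Proposition~\ref{prop:W}(c).
\end{proof}

For the upper bound we fix $z_*\in(0,z_0)$ and write $V(Y,\tau)=U^\ep(Y,z_*,\tau-z_*)$. We use the following comparison statement.

\smallskip
\noindent$(*)$ \emph{Let $\Lambda(Y,\tau)$ be smooth for $\tau_1\le\tau\le\tau_2$ and Lipschitz in $Y$, with $\Lambda_\eta\ge\frac1{12}$. Suppose that $\Lambda_\tau+H_1(D\Lambda)\ge\ep\Delta\Lambda$ wherever $\Lambda<\psi+\nu$. If $V\le\Lambda$ at time $\tau_1\ge z_*$, then $V\le\Lambda$ up to time $\tau_2$.}
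\smallskip

To prove it, note that $U^\ep\le(\psi+\nu)(t+z)$ by \eqref{eq:Gup}. Let $L$ be a Lipschitz constant for both $G$ and $\psi+\nu$. Then
\[
\min\big\{(\psi+\nu)(t+z),\ \Lambda(Y,t+z_*)+L|z-z_*|\big\}
\]
lies above $U^\ep$ at $t=\tau_1-z_*$. Where the second entry is strictly smaller, $\Lambda<\psi+\nu$ at time $t+z_*$. Since $\cH=H_1$ for $\lambda\ge\frac1{20}$ and there is no viscosity in $z$, the minimum is a supersolution of \eqref{eq:U}. This proves $(*)$.

We say that a function $h(X)$ is a \emph{bound at time $\tau$ with error $E\ge0$} if
\[
V(Y,\tau)\le\psi(\tau)+\frac{\eta-\gamma(\tau)+h(X)}{\theta(\tau)}+E\qquad\text{for all }Y .
\]
For fixed $\tau$ and $E$, bounds are preserved by convex combinations and by infima. The next lemma shows that they are transported by $\Gamma_*$.

\begin{lem}\label{lem:track}
Let $q\in[0,1]$, and let $\omega$ be a smooth profile with $|D^2\omega|\le C/\sqrt\ep$. Let $1\le\tau_1<\tau_2$ be times at which $\partial_\vt\Gamma_*(\theta,\cdot)=0$. If $q\omega$ is a bound at time $\tau_1$ with error $E$, then
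\[
q\,\omega\Big(x-\int_{\tau_1}^{\tau_2}b(\theta,q)\,d\tau,\ y\Big)-\int_{\tau_1}^{\tau_2}v(\theta,q)\,d\tau
\]
is a bound at time $\tau_2$ with error $E+C\sqrt\ep\,(\tau_2-\tau_1)$.
\end{lem}

\begin{proof}
Put $\Omega(Y)=\eta+q\omega(X)$ and $\bb(\vt)=(b(\vt,q),0,v(\vt,q))\in\R^{m+2}$. Then $|D\Omega|\le2$ and $\bb(\vt)\cdot D\Omega=\Gamma_*(\vt,qD\omega)$. Define $e=e(Y,\tau)$ implicitly by
\begin{equation}\label{eq:implicit}
\theta e=\Omega\Big(Y-\int_{\tau_1}^\tau\bb(\theta)\,d\tau'-\frac eA\,\bb'(\theta)\Big)-\gamma(\tau).
\end{equation}
The derivative in $e$ of the left side minus the right side is
\[
\mu=\theta+\bb'\cdot D\Omega/A\in[\tfrac12,12].
\]
So $e$ is well defined and smooth. With $\lambda=1/\mu$, differentiating \eqref{eq:implicit} gives $De=\lambda D\Omega$, $|D^2e|\le C/\sqrt\ep$, and
\[
e_\tau=-\lambda\big(\bb\cdot D\Omega+\tfrac12A\theta^2\big)-\lambda\theta'e\,\big(1+\bb''\cdot D\Omega/A\big).
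\]
By \eqref{eq:affine} and \eqref{eq:H1},
\[
H_1(De)\ge\min_\vt\big\{\lambda\bb(\vt)\cdot D\Omega+A(\tfrac12\lambda\vt^2-\vt)\big\}.
\]
The function in braces is convex, and its derivative at $\vt=\theta$ is $A(\lambda\mu-1)=0$. The minimum is therefore attained at $\theta$, and
\[
\psi'+e_\tau+H_1(De)\ge-\lambda\theta'e\,\big(1+\bb''\cdot D\Omega/A\big)\ge0\qquad\text{where }e\le0 .
\]
Since $\nu=0$ for $\tau\ge1$, we can apply $(*)$ to $\Lambda=\psi+e+E+C\sqrt\ep(\tau-\tau_1)$. At $\tau_1$ and $\tau_2$ we have $\bb'=0$, so \eqref{eq:implicit} is explicit there and gives the claim.
\end{proof}

\begin{lem}\label{lem:upper}
If $0<z<z_0$ and $(\omega^\ep(X),\eta,t+z)\in\cR$, then $U^\ep\le\cU(\omega^\ep(X),\eta,t+z)+C\sqrt\ep$.
\end{lem}

\begin{proof}
We take $z_*=z$ and follow the clock. All bounds below have error $C\sqrt\ep$, because Lemma~\ref{lem:track} is used only outside the pause, for a total time of at most $20$. Before using it we mollify $\omega_0$, $\omega_1$ or $\omega^\ep$ at scale $\sqrt\ep$. This is done three times in all, at a cost of $C\sqrt\ep$.

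\emph{Step 1: the start.} For $\tau\le1$, the function $\psi+\eta-\gamma+W^\ep$ solves $\Lambda_\tau+H_1(D\Lambda)=\ep\Delta\Lambda$, by \eqref{eq:H1val} with $\lambda=1$. By \eqref{eq:Gup}, Lemma~\ref{lem:CL} and $(*)$, it lies above $V-C\sqrt\ep$ on $[z_*,1]$. By Proposition~\ref{prop:W}(b), both $0$ and $\omega_0$ are bounds at time $1$. For $\vt\le3$ we have $\Gamma_*=0$ when $q\in\{0,1\}$, so they remain bounds until $\theta=3$.

More generally, $\Gamma_*(\vt,0)=0$ for all $\vt$, so Lemma~\ref{lem:track} with $q=0$ propagates the bound $0$. By convex combination, a bound $q\omega$ may then be replaced by $q'\omega$ for any $q'\in[0,q]$.

\emph{Step 2: the first cascade.} Let $\xi=\sum_kd^k\in K$, with $d^k\in D_k$. Let $q^k\in I_k$ be the slope attached to $d^k$ by Lemma~\ref{lem:copy}(ii). The sequence $q^k$ is nonincreasing and tends to $\frac34$. Before the $k$th step of the cascade we lower the slope to $q^k$, and then apply Lemma~\ref{lem:track}. By induction,
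\[
q^k\omega_0(X-d^1-\dots-d^k)
\]
is a bound after that step, with an error uniform in $k$ and $\xi$. Let $k\to\infty$ and take the infimum over $\xi$. Then $\frac34\omega_1$ is a bound when $\theta=4$.

\emph{Step 3: the pause.} For $4\le\vt\le6$ we have $\Gamma=\Gamma_*=0$ when $q\in\{0,\frac34\}$. So before and after the pause, Lemma~\ref{lem:track} leaves bounds with these slopes unchanged. During the pause, for the same two values of $q$,
\[
\Lambda=\psi+\tfrac15\big(\eta-\gamma+q\,e^{\ep(\tau-\tau_p)\Delta}\omega_1\big)
\]
solves $\Lambda_\tau+H_1(D\Lambda)=\ep\Delta\Lambda$ exactly, by \eqref{eq:H1val}. By $(*)$, the error does not grow. Hence $0$ and $\frac34e^{\ep T\Delta}\omega_1$ are bounds when $\theta=6$.

\emph{Step 4: the end.} As in Step 2, $q\omega^\ep$ is a bound when $\theta=7$, for every $q\in[0,\frac12]$. By Lemma~\ref{lem:track}, $h=q\omega^\ep+q^2/2$ is a bound whenever $8\le\theta\le10$. Fix $\lambda\in[\frac1{10},\frac18]$ and put
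\[
\Lambda=\psi+\lambda(\eta-\gamma+h)+F(\lambda,\theta).
\]
When $\theta=1/\lambda$ we have $F=0$, and so $V\le\Lambda+C\sqrt\ep$. While $1/\lambda\le\theta\le10$, formula \eqref{eq:H1val} gives
\[
\Lambda_\tau+H_1(D\Lambda)=F_\theta-\tfrac12A\lambda(\theta-1/\lambda)^2=0,
\]
and $\ep|\Delta\Lambda|\le C\sqrt\ep$ after mollification. By $(*)$, $V\le\Lambda+C\sqrt\ep$ on this interval. On $\cR$, the minimizer $(\lambda,q)$ in \eqref{eq:cU} lies in the range just covered, and the lemma follows.
\end{proof}

We now restore the full Laplacian and make the datum periodic. The scaling $u\mapsto\rho^{-1}u(\rho\,\cdot,\rho\,\cdot)$ preserves $H$ and replaces $\ep$ by $\ep/\rho$. It is therefore enough to prove both theorems on a cubic torus of any side length.

\begin{prop}\label{prop:torus}
Let $K,K'\subset\R^{m+1}$ be admissible. There is a constant $C_0$ with the following property. For each $T\ge1$ there are $\alpha>0$, and $H,g$ satisfying \eqref{eq:ass} on a cubic torus of dimension $m+3$, such that
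\begin{equation}\label{eq:final}
\big|u^\ep(X,\eta,\alpha z,t)-\cU(\omega^\ep(X),\eta,t+z)\big|\le C_0\sqrt\ep
\end{equation}
for all small $\ep\ge0$, whenever $|x|\le2$, $0<z<z_0$ and $(\omega^\ep(X),\eta,t+z)\in\cR$. Here $u^0=u$.
\end{prop}

\begin{proof}
Set $H(\mathbf p,\lambda,\pi)=\cH(\mathbf p,\lambda,\alpha\pi)$ and $\hat g(Y,\alpha z)=G(Y,z)$. Let $\hat u^\ep$ solve \eqref{eq:HJep} on $\R^{m+3}$ with datum $\hat g$. In the variables $(Y,z)$, it solves \eqref{eq:U} with the extra viscosity $\ep\alpha^{-2}\partial_z^2$. By Lemma~\ref{lem:CL}, it differs from $U^\ep$ by at most $\sqrt\ep$ for $t\le T+20$, once $\alpha=\alpha(T)$ is large. By Lemmas~\ref{lem:lower} and~\ref{lem:upper}, it satisfies \eqref{eq:final} for $\ep>0$.

For $\rho\ge1$, multiply $\hat g$ by a standard cutoff equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Let $g$ be the $5\rho$-periodic extension of the result. Both $g$ and $\hat g$ are $L$-Lipschitz, with $L$ independent of $\rho$. We may thus change $H$ outside $B_{L+1}$, so that \eqref{eq:ass} holds, without affecting any solution.

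The difference $d=u^\ep-\hat u^\ep$ satisfies $|d_t-\ep\Delta d|\le c_1|Dd|$, where $c_1=\sup_{B_L}|DH|$. Initially $|d|\le2L(r-\rho)_+$, where $r$ is the distance to the origin. For large $\rho$ and $t\le T+20$, the maximum principle gives
\[
|d|\le-2L\,\varphi(\rho-c_1t-r)+C_L\,\ep t .
\]
The points in the statement lie in a bounded set. Hence $|d|\le C_L\ep t\le\sqrt\ep$ there, if $\rho$ is large and $\ep$ is small. The case $\ep=0$ follows by passing to the limit, since $\cR$ is open.
\end{proof}

\section{Oscillations and loss of regularity}\label{sec:proofs}

Only the choice of $K$ and $K'$ is left. A subset of $\R^m$ is identified with a subset of $\{y=0\}$, so that $\cM_K\omega_0=y+\dist(x,K)$. It suffices to treat $n=5$ in Theorem~\ref{thm:1} and $n=4$ in Theorem~\ref{thm:2}. In higher dimensions we take $g$ independent of the extra variables.

Let $m=2$. For a large integer $N$ put
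\begin{equation}\label{eq:K}
K=\sum_{k\ge1}3^{-k}D,\qquad D=\{(1,0),(2,0)\}\cup\Big\{\Big(0,\frac j{30N}\Big):0\le j\le N\Big\}.
\end{equation}
Then $[0,1]\times\{0\}\subset K\subset\{x_2\ge0\}$. Let $Z$ be a standard Gaussian vector in $\R^2$. For $\kappa,s>0$ define
\[
h_s(x_1)=\min_{r\in\R}\big\{\E\dist\big((x_1,r)+sZ,K\big)+\kappa r\big\}.
\]

\begin{lem}\label{lem:osc}
There are $N$, $\kappa\in(0,\frac1{90}]$ and $C_1$ such that the following hold for all small $s>0$.
\begin{enumerate}
\item[(a)] On $[0,1]$ we have $\kappa s/2\le h_s\le2s$, and every minimizer satisfies $|r|\le2s/\kappa$.
\item[(b)] Every triadic interval $J\subset[0,1]$ with $|J|\ge C_1s$ contains a point where $h_s\le s/10$ and a point where $h_s\ge s/2$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dist(x,K)+\kappa x_2\ge\kappa|x_2|$ and
\[
\E|r+sZ_2|\ge\max\big\{|r|,\ s\sqrt{2/\pi}\big\}.
\]
Taking $r=0$ gives $h_s\le s\E|Z|\le2s$. These facts prove (a).

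To find a low value, fix $r_0\ge1$ with $\E(|Z|-r_0)_+\le\frac1{30}$. Choose $N\ge180r_0$ and $\kappa=1/(90r_0)$. Let $\ell$ be the power of $\frac13$ in $[60r_0s,180r_0s)$. If $C_1$ is large, $J$ contains a triadic interval $J'$ of length $\ell$ that is the left third of its parent. Then $K$ contains the segments $J'\times\{\ell j/(30N)\}$ for $0\le j\le N$. So every point of the rectangle $J'\times[0,\ell/30]$ is within $\ell/(30N)\le s/30$ of $K$. The center of this rectangle has height at most $3r_0s$, and the disc of radius $r_0s$ around it lies in the rectangle. At the midpoint of $J'$, therefore,
\[
h_s\le\frac s{30}+s\,\E(|Z|-r_0)_++3\kappa r_0s\le\frac s{10}.
\]

To find a high value, let $x_*$ be the midpoint of $J$, and put $d=|J|/(30N)$. We claim that
\begin{equation}\label{eq:cone}
K\subset\big\{0\le\xi_2\le|\xi_1-x_*|/10\big\}\cup\{\xi_2\ge d\}.
\end{equation}
Let $\xi\in K$ with $0<\xi_2<d$. Let $k$ be the first index in \eqref{eq:K} at which the digit of $\xi$ has positive height. Then $3^{-k}<|J|$ and $\xi_2\le3^{-k}/20$. Moreover, $\xi_1$ lies in a left third of length $3^{-k}$, whereas $x_*$ is the midpoint of a middle third of that length. So $|\xi_1-x_*|\ge3^{-k}/2$, which proves \eqref{eq:cone}.

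The function $\phi(x)=0.99\,(|x_2|-|x_1-x_*|/10)$ is $1$-Lipschitz and is nonpositive on the first set in \eqref{eq:cone}. Hence
\[
\dist(x,K)\ge\min\{\phi(x),d-x_2\}\ge\phi(x)-(2|x_2|-d)_+ .
\]
Let $r$ be a minimizer for $h_s(x_*)$. Since $|r|\le2s/\kappa$, we have $\E(2|r+sZ_2|-d)_+\le s/10$ if $C_1$ is large. Thus
\[
h_s(x_*)\ge(0.99-\kappa-0.099)\sqrt{2/\pi}\;s-\frac s{10}\ge\frac s2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $K$ and $\kappa$ from Lemma~\ref{lem:osc}. With $\mathbf v=(0,1,\kappa)$, let
\[
K'=\{r\mathbf v:|r|\le2\}=\sum_{k\ge1}\{\pm2^{1-k}\mathbf v\}.
\]
Both sets are admissible. Put $s=\sqrt{2\ep T}$. For $0\le x_1\le1$, $|x_2|\le1$ and small $\ep$, definition \eqref{eq:omega} and Lemma~\ref{lem:osc}(a) give
\[
\omega^\ep=y-\kappa x_2+h_s(x_1),\qquad\omega^0=y-\kappa x_2 .
\]
The constant $C_0$ in Proposition~\ref{prop:torus} does not depend on $T$. We can therefore fix $T$ so large that
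\[
C_0\sqrt\ep\le c_0\kappa s/4 .
\]
Let $H$ and $g$ be given by that proposition. Let $O$ be a small open box on whose closure $0<x_1<1$, $|x_2|<1$, $0<z<z_0$ and $(y-\kappa x_2,\eta,t+z)\in\cR$.

In $O$ we have $u=\cU(y-\kappa x_2,\eta,t+z)$. This function is smooth, which proves (i), and it is independent of $x_1$. By \eqref{eq:slope} and \eqref{eq:final},
\[
u^\ep-u\ge c_0h_s-C_0\sqrt\ep\ge c_0\kappa s/4\qquad\text{in }O,
\]
which proves (ii).

For (iii), let $\ell$ be the power of $\frac13$ in $[C_1s,3C_1s)$. Consider a segment in $O$, parallel to the $x_1$-axis, on which $x_1$ ranges over a triadic interval $J$ of length $\ell$. By Lemma~\ref{lem:osc}(b), \eqref{eq:slope} and \eqref{eq:final},
\[
\int_J|u^\ep_{x_1}-u_{x_1}|\,dx_1\ge\operatorname*{osc}_Ju^\ep\ge\tfrac25c_0s-2C_0\sqrt\ep\ge\tfrac15c_0s\ge\frac{c_0}{15C_1}|J| .
\]
Such intervals cover any given interval up to a length $2\ell$, which tends to $0$ with $\ep$. Fubini's theorem and Fatou's lemma now give (iii).
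\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $m=1$, $T=1$ and $K'=\{0\}$. Since $\varpi(0+)=0$, we can choose $b_k>0$ with
\[
\sum_{k\ge1}b_k\le\tfrac12,\qquad\limsup_{k\to\infty}\frac{b_k}{\varpi(2^{-k})}=\infty .
\]
Put $\ell_k=2^{-k}(1-b_1-\dots-b_k)$ and
\[
K=\sum_{k\ge1}\{0,\ \ell_{k-1}-\ell_k\}.
\]
This is an admissible Cantor set. At stage $k$ of its construction, a gap of length $2r_k$, where $r_k=2^{-k}b_k$, is removed from the middle of each of $2^{k-1}$ intervals of length $\ell_{k-1}$.

Since $0\in K$, Proposition~\ref{prop:torus} with $\ep=0$ provides an open box $O$, whose $x$-side contains $[0,\ell_{k_0}]$ for some $k_0$, on which
\[
u=\cU\big(y+\dist(x,K),\eta,t+z\big),
\]
with the argument of $\cU$ in $\cR$. By \eqref{eq:slope}, $u_x\ge c_0$ over the left half of each gap, and $u_x\le-c_0$ over the right half. For $k>k_0$, the interval $[0,\ell_{k_0}]$ contains $2^{k-1-k_0}$ gaps of stage $k$. Hence, on each line in $O$ parallel to the $x$-axis,
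\[
\int|u_x(x+r_k)-u_x(x)|\,dx\ge2c_0\,2^{k-1-k_0}r_k=c_02^{-k_0}b_k .
\]
Integrating in the other space variables and using $\varpi(r_k)\le\varpi(2^{-k})$ completes the proof.
\end{proof}

\begin{rem}
We do not claim that the dimensions are optimal. Our argument leaves (Q1) open for $2\le n\le4$, and (Q3) open for $n=2,3$. It also relies on cutoff functions and on infinitely many steps accumulating at a point, so it does not cover real analytic Hamiltonians.
\end{rem}

\end{document}
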